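# Freezing, localization and aging for planar diffusions time-changed by Gaussian multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the diffusion on $\mathbb R^2$ with conductance $e^{\gamma V}$ and speed measure $e^{\beta V}dx$, where $V$ is a regularized log-correlated Gaussian field and $0<\gamma<2\beta$. We prove that it has a scaling limit in every phase of the chaos, including the critical phase $\beta=2$ and the frozen phase $\beta>2$. In the frozen phase the limiting speed measure is purely atomic. The limit is nevertheless a strong Markov process with continuous paths, and at each fixed time it sits on an atom. As an example, we prove a dynamical transition at $\gamma=2$ for a Brownian particle in a planar log-correlated potential. For $\gamma>2$ the particle travels a distance $t^{1/(2\gamma)}(\log t)^{3/8}$ in time $t$, its quenched law concentrates on a bounded number of unit squares, and it ages. For $\gamma\le2$ there is neither localization nor aging in this sense.

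## 1 Introduction

Gaussian multiplicative chaos (GMC) is the random measure formally given by $e^{\beta V}dx$, where $V$ is a log-correlated Gaussian field. In the plane it has three phases. It is atomless for $\beta<2$ [K] and, after a logarithmic renormalization, for $\beta=2$ [DRSV1, DRSV2]. For $\beta>2$ it freezes into a purely atomic measure [MRV].

Brownian motion time-changed by subcritical chaos is Liouville Brownian motion [GRV, Be]. Ooi [O] asked when processes time-changed by GMC converge, and gave sufficient conditions in the $L^2$-regime. Chen and Yu [CY] obtained random walk approximations for all $\beta<2$. In these works the underlying process is independent of the field. This rules out a diffusion limit in the frozen phase, since planar Brownian motion never visits the atoms.

The same obstruction appears in trap models. In dimension one, points are not polar. The limit is then the diffusion of Fontes, Isopi and Newman [FIN], which has an atomic speed measure, ages, and localizes much as Sinai's walk does [G]. See [CHK] for other spaces with non-polar points. In higher dimensions the known limits are fractional kinetics processes [BC] or, for traps given by the planar free field, jump processes [CGL].

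For a particle that moves *in* the potential, the field determines the conductance as well as the clock. Castillo and Le Doussal [CL] predicted that the dynamical exponent of such a particle freezes at low temperature. Biskup, Ding and Goswami [BDG] identified the exponent of the expected exit time for the lattice model. Biskup [Bi, Problem 16.13] asked for a scaling limit with continuous, nonconstant paths. At weak disorder, Ding and Wang [DW] proved tightness, and Armstrong, Bou-Rabee and Kuusi [ABK] proved convergence in all dimensions $d\ge2$. These two results are perturbative and do not reach the transition. This leaves the following question.

*Does a diffusion in a log-correlated potential have a scaling limit at and beyond the freezing point, and how does freezing show in its motion?*

We answer this question for planar $\star$-scale invariant fields. We do not treat lattice fields. The limit exists and is a diffusion. In the frozen phase it is a two-dimensional counterpart of the diffusion of [FIN]. Heuristically, the atoms lie at points where the conductance is also very large, and this makes them non-polar.

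The proof needs convergence of capacities at arbitrary disorder, and several of its ingredients are adapted from earlier work. The self-improving variance bound and the use of conformal maps for crossing estimates come from Liouville first passage percolation [DF, DDDF]. We close the variance bound with Talagrand's hypercontractive argument [T] and an averaging over translations in the spirit of [BKS]. For uniqueness we improve an optimal comparison constant by Cameron–Martin shifts. This strategy is due to Gwynne and Miller [GM], and was used for energies in [ABK]. Our shifts insert a ring of small self-dual resistors, a construction that needs no smallness of the disorder.

Section 2 states the main results. Section 3 proves them, with one proposition postponed to Section 4. Section 5 gives two examples, the first being the long-time behaviour of the Brownian particle. Appendix A contains the deterministic potential theory.

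## 2 Setting and main results

Write $B(x,r)$ for a disc and $A(x;r,s)$ for an annulus. Let $k\ge0$ be smooth, radial, radially non-increasing and supported in $B(0,1/2)$, with $\int k^2=1$. Let $W$ be white noise on $\mathbb R^2\times(0,\infty)$ with intensity $u^{-3}dy\,du$. Set
$$h_{s,t}(x)=\int_{s<u\le t}k\Big(\frac{x-y}u\Big)W(dy,du),\qquad g(x)=\int_{u>1}\Big[k\Big(\frac{x-y}u\Big)-k\Big(\frac yu\Big)\Big]W(dy,du),$$
and put $h_\varepsilon=h_{\varepsilon,1}$ and $V_\varepsilon=h_\varepsilon+g$ for $\varepsilon\in(0,1]$. These fields are smooth. The law of $h_{s,t}$ is invariant under Euclidean motions and change of sign, its range of dependence is $t$, and $h_{rs,rt}(r\,\cdot)$ has the law of $h_{s,t}$. The covariance of $h_\varepsilon$ is nonnegative and equals $\log_+\frac1{|x-y|\vee\varepsilon}+O(1)$.

Fix $\beta>0$. With $\ell=1+\log(1/\varepsilon)$, define
$$c_\varepsilon=\begin{cases}\varepsilon^{\beta^2/2}&\beta<2,\\ \varepsilon^2\ell^{1/2}&\beta=2,\\ \varepsilon^{2\beta-2}\ell^{3\beta/4}&\beta>2,\end{cases}\qquad z=\begin{cases}2+\beta^2/2&\beta\le2,\\2\beta&\beta\ge2,\end{cases}$$
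and let $M_\varepsilon=c_\varepsilon e^{\beta h_\varepsilon}dx$ and $\mu_\varepsilon=e^{\beta g}M_\varepsilon$. We use the following known facts about the vague limit $M$ of $M_\varepsilon$.

- For $\beta<2$, $M_\varepsilon$ converges almost surely, and its moments of order $q<4/\beta^2$ on bounded sets are bounded in $\varepsilon$ [K].
- For $\beta=2$, $M_\varepsilon$ converges in probability to a multiple of the critical chaos $M'$ [DRSV1, DRSV2].
- For $\beta>2$, $M_\varepsilon$ converges in law, and $\mathbb Ee^{-\int f\,dM}=\mathbb E\exp(-C\int f^{2/\beta}dM')$ for $f\ge0$ [MRV].

In all cases $M$ has full support. It is atomless for $\beta\le2$ and purely atomic for $\beta>2$. We put $\mu=e^{\beta g}M$.

**Definition 2.1.** For $\gamma>0$, let $Z^\varepsilon$ be the diffusion with generator
$$\mathcal L_\varepsilon=\frac1{2c_\varepsilon}e^{-\beta V_\varepsilon}\operatorname{div}\big(e^{\gamma V_\varepsilon}\nabla\,\cdot\,\big).$$
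It is the time change by $\mu_\varepsilon$ of the diffusion generated by $\frac12\operatorname{div}(e^{\gamma V_\varepsilon}\nabla\cdot)$. Its quenched law started from $x$ is denoted by $P^\varepsilon_x$.

We regard $x\mapsto P_x^\varepsilon$ as a continuous map into the probability measures on $C([0,\infty);\mathbb R^2)$, and give such maps the topology of locally uniform convergence.

**Theorem 2.2.** *Let $0<\gamma<2\beta$. As $\varepsilon\to0$, the triple $(W,\mu_\varepsilon,(P^\varepsilon_x)_x)$ converges in law to a triple $(W,\mu,(P_x)_x)$, in which $(P_x)_x$ is a function of $(W,\mu)$. For $\beta\le2$ the convergence holds in probability.*

*Almost surely, $(P_x)_x$ defines a conservative, $\mu$-symmetric strong Markov process $Z$ with continuous paths. It leaves every disc in finite time, and $P_x(Z_t\in\cdot)\ll\mu$ for all $x$ and all $t>0$.*

Below, $\lim_{R\to\infty}\lim_{\varepsilon\to0}$ means that the upper and lower limits in $\varepsilon$ both tend to the stated value as $R\to\infty$.

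**Theorem 2.3.** *Let $0<\gamma<2\beta$, and fix $x\in\mathbb R^2$ and $s,t>0$.*

*(1) If $\beta>2$, then $Z_t$ is almost surely an atom of $\mu$. For every $\eta>0$ there is $N$ such that, for all small $\varepsilon$, with probability at least $1-\eta$ some $N$ squares of side $\varepsilon$ carry mass at least $1-\eta$ of $P^\varepsilon_x(Z^\varepsilon_t\in\cdot)$.*

*(2) If $\beta>2$, and $\tilde Z^\varepsilon$ is an independent copy of $Z^\varepsilon$ in the same environment, then*
$$\lim_{R\to\infty}\lim_{\varepsilon\to0}\mathbb E\,P_x^\varepsilon\big(|Z^\varepsilon_{t+s}-Z^\varepsilon_t|\le R\varepsilon\big)=\mathbb E\,P_x(Z_{t+s}=Z_t)\in(0,1),$$
$$\lim_{R\to\infty}\lim_{\varepsilon\to0}\mathbb E\,(P_x^\varepsilon)^{\otimes2}\big(|Z^\varepsilon_t-\tilde Z^\varepsilon_t|\le R\varepsilon\big)=\mathbb E\sum_yP_x(Z_t=y)^2>0.$$

*(3) If $\beta\le2$, then $\sup_yP^\varepsilon_x(|Z_t^\varepsilon-y|\le R\varepsilon)\to0$ in probability for every $R$, and both limits in (2) are zero.*

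## 3 Proof of the main results

Subsection 3.1 collects what we need about the chaos. In Subsection 3.2 we bound capacities uniformly in $\varepsilon$ and state their convergence, which is proved in Section 4. These bounds give tightness in Subsection 3.3. We then prove convergence of heat kernels, from which both theorems follow.

We use the notation of Appendix A: energy $\mathcal E_b$, energy measure $\Gamma_b$, condensers, and $\operatorname{cap}_b(x,r)$ for the capacity of $A(x;r,2r)$ in the medium $b$. We put $a_\varepsilon=e^{\gamma h_\varepsilon}$ and $r_j=2^{-j}$. Constants $c,C$ may change from line to line and never depend on $\varepsilon$.

### 3.1 Convergence of GMC

For $\varepsilon\le r\le1$, scaling gives
$$M_\varepsilon(dx)=\frac{c_\varepsilon}{c_{\varepsilon/r}}\,r^2e^{\beta h_r(x)}\,\tilde M(r^{-1}dx),\tag{3.1}$$
where $\tilde M$ is a copy of $M_{\varepsilon/r}$ that is independent of the noise at scales above $r$. Put $q_*=4/\beta^2$ for $\beta\le2$ and $q_*=2/\beta$ for $\beta\ge2$.

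**Lemma 3.1.** *The pair $(W,M_\varepsilon)$ converges in law. For every square $Q$ and $0<q<q_*$, we have $\sup_\varepsilon\mathbb EM_\varepsilon(Q)^q<\infty$.*

*Proof.* By (3.1), $M_\varepsilon$ converges jointly with the noise at scales above any fixed $r$. This identifies every limit point of the tight pair.

For the moments we may assume $\beta\ge2$ and $Q=[0,1]^2$. Choose $C_0$ with $\mathbb P(M_\varepsilon(Q)>C_0)\le1/4$ for all $\varepsilon$. Fix $\alpha\in(0,2)$ and a small $\eta>0$.

The chaos $r^{\alpha^2/2}e^{\alpha h_r}dx$ has a positive limit. By the Cameron–Martin formula, it is asymptotically carried by the set where $h_r=(\alpha+o(1))\log(1/r)$. Also, $r\sup_Q|\nabla h_r|=O(\sqrt{\log(1/r)})$ in probability. Hence, for small dyadic $r$, the following holds with probability at least $3/4$: there are $r^{-2+\alpha^2/2+\eta}$ dyadic subsquares of $Q$ of side $r$, at mutual distance at least $r$, on which $h_r\ge(\alpha-\eta)\log(1/r)$.

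Given $h_r$, (3.1) bounds their $M_{\varepsilon r}$-masses from below by $r^{\beta(2-\alpha+\eta)}$ times independent copies of $M_\varepsilon(Q)$. With probability at least $1/2$ the squares exist and all these masses are at most $C_0$. Therefore
$$\mathbb P\big(M_\varepsilon(Q)>C_0r^{-\beta(2-\alpha+\eta)}\big)\le Cr^{2-\alpha^2/2-\eta}.$$
The resulting tail exponent tends to $2/\beta$ as $\eta\to0$ and then $\alpha\to2$. ∎

**Lemma 3.2.** *Let $\beta>2$ and let $Q$ be a square.*

*(1) For each $\eta>0$ there is $N$ such that, with probability at least $1-\eta$, some $N$ squares of the grid $\varepsilon\mathbb Z^2$ carry all but $\eta$ of $M_\varepsilon(Q)$.*

*(2) The quantity $M_\varepsilon^{\otimes2}\{(y,y')\in Q^2:R\varepsilon<|y-y'|<1/R\}$ tends to $0$ in probability as $\varepsilon\to0$ and then $R\to\infty$.*

*Proof.* Write $M_\varepsilon=\varepsilon^{-2}e^{\beta(h_\varepsilon-m)}dx$, where $m=2\log(1/\varepsilon)-\frac34\log\ell$. For $\beta'\in(2,\beta)$, the mass of $\{h_\varepsilon<m-A\}$ is at most $e^{-(\beta-\beta')A}$ times the mass of the chaos with parameter $\beta'$. The latter is tight.

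Let $\bar h(x)$ be the value of $h_\varepsilon$ at the lower left corner of the grid square containing $x$. The fields $\bar h$ and $h_\varepsilon+(h_\varepsilon-\bar h)/\beta$ have the covariance of $h_\varepsilon$ up to a bounded error. By Kahane's convexity inequality [K] and Lemma 3.1, their chaoses, normalized by $c_\varepsilon$, have tight mass on $Q$.

Tightness for the second field shows that $\{h_\varepsilon-\bar h>A\}$ has small $M_\varepsilon$-mass when $A$ is large. So $M_\varepsilon$ is nearly carried by the squares on which $\bar h\ge m-2A$. Tightness for the first field shows that the number of these squares is tight. This proves (1).

For (2) we use [DRZ, Lemma 3.3]. Consider centred Gaussian fields on $\{1,\dots,N\}^2$ with covariance $\log N-\log_+|u-v|+O(1)$, and fix $A$. That lemma implies that the probability of finding $u,v$ with $R\le|u-v|\le N/R$, at both of which the field exceeds $2\log N-\frac34\log\log N-A$, tends to $0$ as $N\to\infty$ and then $R\to\infty$. Apply this to the values of $h_\varepsilon$ on the grid. ∎

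### 3.2 Estimates of capacities

Here $\gamma>0$ is arbitrary. We call $h^r=h_{r\vee\varepsilon}$ the *coarse field* and $h_\varepsilon-h^r$ the *fine field* at scale $r$. The pair $(x,r)$ is *$K$-good* if $r|\nabla h^r|\le K$ on $B(x,64r)$ and, with $\lambda=e^{\gamma h^r(x)}$,
$$\operatorname{cap}_{a_\varepsilon}(x,s)\le K\lambda,\qquad\operatorname{cap}_{1/a_\varepsilon}(x,s)\le K/\lambda\qquad(s=8r,16r,32r).$$

**Lemma 3.3.** *Given $\eta>0$ and $n\ge1$, there are $p>0$ and $C$ with the following property. Suppose that $\kappa\ge1$ and $\mathbb P(\operatorname{cap}_{a_{\varepsilon'}}(0,1)>\kappa)\le p$ for all $\varepsilon'\in[\varepsilon,1]$. Fix $x$, and points $x_j$ with $|x_j-x|\le r_j$. Then, with probability at least $1-C2^{-nJ}$, the pair $(x_j,r_j)$ is $C\kappa$-good for all but $\eta J$ of the indices $j\le J$.*

*We may in addition require, at scale $j$, any event of probability at least $1-p$ that is determined by the noise in $A(x;r_j/4,2^7r_j)\times(0,r_j]$.*

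*Proof.* Consider the six capacities computed with the fine field. By scaling and symmetry, for $j>5$ they are at most $C\kappa$ outside an event of probability $7p$. They depend only on the noise in the stated region. These regions are disjoint when $j$ runs through a residue class modulo $9$. For small $p$, a binomial estimate therefore bounds the number of failures.

Next, $r_j\sup_{B(x,2^7r_j)}|\nabla h^{r_j}|\le\sum_{i\le j}2^{i-j}N_i$, where the variables
$$N_i=r_i\sup_{B(x,2^7r_i)}|\nabla(h^{r_i}-h^{r_{i-1}})|$$
are independent and have uniform Gaussian tails. By Chernoff's bound, $\sum_{i\le J}N_i\le CJ$ outside probability $2^{-nJ}$. So the gradient bound holds, with a large constant, at all but $\eta J/2$ scales. At those scales the coarse field changes the capacities by the factor $\lambda^{\pm1}$, up to a constant. ∎

With $n\ge3$, a union bound makes the conclusion simultaneous for all $x\in r_J\mathbb Z^2$ in a bounded set.

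**Proposition 3.4.** *For every $q>0$, $\sup_\varepsilon\mathbb E\operatorname{cap}_{a_\varepsilon}(0,1)^q<\infty$.*

*Proof.* **Step 1. The capacity of $A(0;11/8,13/8)$ is at most $C$ with probability at least $c$.**

We may assume that $\varepsilon$ is small. Every crossing of this annulus contains a crossing of one of finitely many vertical or horizontal strips of width $w=1/20$. Sort these subcurves by their endpoints, to precision $\delta=we^{-\pi}/2$. This gives finitely many curve families $\mathcal C_i$.

Suppose $\mathcal C_i$ crosses a vertical strip, from within $\delta$ of a point $p$ on its left side to within $\delta$ of a point $p'$ on its right side. In complex notation put
$$\Psi(x)=\kappa\big[\operatorname{Log}(x-p+\delta)-\operatorname{Log}(p'+\delta-x)\big].$$
This map is conformal near a closed rectangle $U$ whose interior contains all the curves. Choose $\kappa$ so that $|\Psi'|\le1$ on $U$. Since $|\operatorname{Im}\Psi|<\pi\kappa$, every image curve contains a left–right crossing of the square $[-\pi\kappa,\pi\kappa]^2$. By duality and symmetry, the conductance of a square is at most $1$ with probability at least $1/2$.

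The map $(y,u)\mapsto(\Psi(y),|\Psi'(y)|u)$ preserves $u^{-3}dy\,du$. Push $W|_{U\times(0,1]}$ forward by this map, complete it to a white noise, and let $\tilde h_\varepsilon$ be the resulting field. On the curves we can write
$$h_\varepsilon=\tilde h_\varepsilon\circ\Psi+\xi+\zeta,$$
where $\xi$ is the contribution to $h_\varepsilon$ of $\{y\in U,\ \varepsilon<u\le\varepsilon/|\Psi'(y)|\}$. The field $\xi$ has bounded variance and is independent of $(\tilde h_\varepsilon,\zeta)$.

Apart from smooth contributions of scales bounded below, $\zeta$ has the kernel
$$k\Big(\frac{x-y}u\Big)-k\Big(\frac{\Psi(x)-\Psi(y)}{\Psi'(y)u}\Big).$$
This kernel is $O(u)$, has bounded $x$-gradient, and vanishes for $|x-y|>Cu$. Hence $\mathbb E\zeta(x)^2\le C$ and $\mathbb E(\zeta(x)-\zeta(x'))^2\le C|x-x'|$, so $\mathbb E\sup|\zeta|\le C$.

The modulus is concave in the medium and conformally invariant. Therefore
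$$\mathbb E\big[\operatorname{Mod}_{a_\varepsilon}(\mathcal C_i)\,\big|\,\tilde h_\varepsilon,\zeta\big]\le Ce^{\gamma\sup|\zeta|}\operatorname{Mod}_{\exp(\gamma\tilde h_\varepsilon)}(\Psi\mathcal C_i),$$
and $\operatorname{Mod}_{a_\varepsilon}(\mathcal C_i)\le C$ with probability at least $1/4$. These events are decreasing in a positively correlated Gaussian field, so they are positively associated [P]. Subadditivity of the modulus completes Step 1.

**Step 2. Tightness.** Let $F$ be the average over $x\in B(0,1/8)$ of the logarithm of the capacity of $A(x;5/4,7/4)$. Let $\mathsf e$ be the corresponding average of the energy measures of the potentials, each normalized to have mass one. By monotonicity, $e^F$ lies between $\operatorname{cap}_{a_\varepsilon}(0,1)$ and the capacity in Step 1.

Fix $\varepsilon_0$ and put $\sigma^2=\sup_{\varepsilon\ge\varepsilon_0}\operatorname{Var}F$. This is finite by the Gaussian Poincaré inequality. Step 1 and Chebyshev's inequality give $\mathbb EF\le C(1+\sigma)$. So, for $\varepsilon\ge\varepsilon_0$, Lemma 3.3 applies with $\eta=1/2$, $n=3$ and $\kappa=e^{C(1+\sigma)}$.

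By Lemma A.2(1), each $K$-good scale reduces the energy of a disc by the factor $1-1/(5K^2)$. Hence
$$\mathbb E\sup_y\mathsf e(B(y,t))\le Ct^\delta\quad(t\le1),\qquad\delta=e^{-C(1+\sigma)}.$$
Stationarity and the averaging over $x$ also give $\mathbb E\,\mathsf e(B(y,t))\le Ct^2$.

The Malliavin derivative of $F$ is $D_{y,t}=\gamma\int k((x-y)/t)\,\mathsf e(dx)$ for $\varepsilon<t\le1$, and it vanishes for other $t$. The last two estimates give
$$\int\|D_{y,t}\|_1^2\,dy\le Ct^4,\qquad\int\|D_{y,t}\|_2^2\,dy\le Ct^{2+\delta}.$$
Let $T_s$ be the Ornstein–Uhlenbeck semigroup and $\vartheta=\tanh s$. Hypercontractivity and interpolation give $\|T_sD\|_2\le\|D\|_1^\vartheta\|D\|_2^{1-\vartheta}$. By Hölder's inequality in $y$,
$$\operatorname{Var}F=2\int_0^\infty e^{-2s}\iint\|T_sD_{y,t}\|_2^2\,\frac{dy\,dt}{t^3}\,ds\le C\int_0^\infty\frac{e^{-2s}\,ds}{\delta+\tanh s}\le C\log\frac2\delta .$$
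Thus $\sigma^2\le C(1+\sigma)$, and $\sigma$ is bounded independently of $\varepsilon_0$. This proves tightness.

**Step 3. Moments.** Let $s=r_J$ and let $A$ be large. Consider the $O(1/s)$ points of $s\mathbb Z^2$ within distance $s$ of the circle $|x|=3/2$. By Step 2 and Lemma 3.3, outside probability $Cs^{A^2}$ each of them has a $K$-good scale $r\in[s,\sqrt s]$, where $K=K(A)$. Outside probability $CJs^{A^2/2-1}$, the corresponding coarse fields are all at most $A\log(1/s)$.

The maximum of the potentials of the annuli $A(x;8r,16r)$ equals $1$ on the circle and is supported in $A(0;1,2)$. So $\operatorname{cap}_{a_\varepsilon}(0,1)\le Cs^{-1-\gamma A}$ outside the two exceptional events. The resulting tail exponent tends to infinity with $A$. ∎

By scaling, the capacities $\operatorname{cap}_{a_\varepsilon^{\pm1}}(x,s)$ have moments bounded by powers of $1/s$. By Lemma A.1, the capacity of each condenser is tight in $(0,\infty)$.

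**Corollary 3.5.** *There is $\alpha>0$ such that, for each $R$, a tight family $\Theta_\varepsilon$ has the following property. Let $b=a_\varepsilon$ or $b=e^{\gamma V_\varepsilon}$, let $y\in B(0,R)$ and $s\le1$. Let $u$ be harmonic up to a plate in $B'=B(y,s^{1/4})$, in the sense of Appendix A. Then*
$$\operatorname*{osc}_{B(y,s)}u\le\Theta_\varepsilon s^\alpha\operatorname*{osc}_{B'}u,\qquad\mathcal E_b(u;B(y,s))\le\Theta_\varepsilon s^\alpha\mathcal E_b(u;B').$$

*Proof.* Apply Lemma 3.3 with $\eta=1/4$ at the nearest grid point, and iterate Lemma A.2 over the good scales. The alternative required in Lemma A.2(2) fails for at most three scales. The failure probabilities are summable in $J$. At small scales the smooth field $g$ changes $K$ by at most a fixed factor. ∎

The proof of the next proposition is postponed to Section 4.

**Proposition 3.6.** *For every condenser, its capacity in the medium $e^{\gamma V_\varepsilon}$ converges in probability to a limit in $(0,\infty)$.*

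### 3.3 Tightness

From now on $0<\gamma<2\beta$ and $b=e^{\gamma V_\varepsilon}$. Let $\tau_D$ be the exit time from a disc $D$, and $G_D$ the Dirichlet Green function of $-\operatorname{div}(b\nabla\cdot)$. The expected occupation measure of $Z^\varepsilon$ before $\tau_D$ is $2G_D(y,x)\mu_\varepsilon(dx)$.

**Lemma 3.7.** *There is $\alpha>0$ such that, for each $R$, a tight family $\Theta_\varepsilon$ satisfies the following for all discs $D\subset B(0,R)$.*

*(1) $\sup_yE^\varepsilon_y\tau_D\le\Theta_\varepsilon(\operatorname{diam}D)^\alpha$ and $\sup_y\int G_D(y,x)^{1+\alpha}\mu_\varepsilon(dx)\le\Theta_\varepsilon$.*

*(2) Let $w$ be continuous, with $|w|\le1$ and $|\mathcal L_\varepsilon w|\le1$ in $D$. Then $|w(x)-w(y)|\le\Theta_\varepsilon|x-y|^\alpha$ for $x,y\in D$ at distance at least $1$ from $\partial D$. If $w$ vanishes outside $D$, this holds for all $x,y$.*

*Proof.* Let $R_j(y)$ be the maximum of $\operatorname{cap}_{1/b}(x',r_j)$ over $x'\in r_j\mathbb Z^2\cap B(y,Cr_j)$. Fix $x\ne y$ and let $t=G_D(y,x)$. The function $G_D(y,\cdot)\wedge t$ has energy $t$, and satisfies the maximum principle away from $y$.

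Cover the ray from $x$ to $\partial D$ that points away from $y$ by grid discs whose radii are small multiples of their distances to $y$. There are boundedly many discs at each scale. Lemma A.1 and the Cauchy–Schwarz inequality give $t\le C(t\sum_jR_j(y))^{1/2}$, that is,
$$G_D(y,x)\le C\sum_{j:\ c|x-y|\le r_j\le\operatorname{diam}D}R_j(y).\tag{3.2}$$

Let $Y_j(y)=R_j(y)\,\mu_\varepsilon(B(y,Cr_j))$, and let $r=r_j\ge\varepsilon$. By (3.1) and Proposition 3.4, for $y$ within distance $r$ of a grid point $x$,
$$Y_j(y)\le C_g\,(1+j)^Cr^ze^{(\beta-\gamma)h_r(x)}\,\tilde M(B(0,C))\,\zeta.$$
Here $C_g$ depends only on $g$ and $R$. The measure $\tilde M$ is a copy of $M_{\varepsilon/r}$ independent of $h_r$, and $\zeta$ has bounded moments of all orders. By Lemma 3.1 and Hölder's inequality, for $q<q_*$ the $q$-th moment of the right side divided by $C_g$ is at most $r^{qz-q^2(\beta-\gamma)^2/2-o(1)}$. Direct substitution shows that
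$$q_*z-\tfrac12q_*^2(\beta-\gamma)^2>2\iff|\beta-\gamma|<\beta.\tag{3.3}$$
A union bound over the $O(r^{-2})$ grid points therefore gives $\sup_yY_j(y)\le\Theta_\varepsilon r_j^\delta$ for some $\delta\in(0,1)$ and all $r_j\ge\varepsilon$. For $r_j<\varepsilon$, the bound at scale $\varepsilon$ holds with the additional factor $(r_j/\varepsilon)^2$, so the same estimate is valid. In the same way, $R_j\le\Theta_\varepsilon r_j^{-C}$.

Integrating (3.2) gives the first bound in (1). The second integral is at most $C\sum_j(1+|j|)^CR_j^\alpha Y_j$, which is bounded when $\alpha$ is small.

For (2), decompose $w$ on $D\cap B(y,s^{1/4})$ into a harmonic function and a potential. The potential is bounded by the expected exit time from $B(y,s^{1/4})$. Now apply Corollary 3.5, with $D^c$ as the plate. ∎

**Lemma 3.8.** *For all $R,s,T>0$, the quantities*
$$\sup_{|x|\le R}P^\varepsilon_x(\tau_{B(x,s)}\le t)\qquad\text{and}\qquad\sup_{|x|\le R}P^\varepsilon_x(\tau_{B(0,R')}\le T)$$
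*tend to $0$ in probability, uniformly in $\varepsilon$, as $t\to0$ and $R'\to\infty$ respectively.*

*Proof.* **Short times.** Fix $(x,r)$ and put $\rho=8r$, $S=A(x;\rho,2\rho)$ and $D=B(x,8\rho)$. Let $w=\int_SG_D(\cdot,y)\mu_\varepsilon(dy)$, and let $t_r=\mu_\varepsilon(S)e^{-\gamma(h^r+g)(x)}$. Suppose that $(x,r)$ is $K$-good, with $r$ so small that $g$ oscillates by at most $1$ on $D$.

We first bound $w$ from below. By Lemma A.2(2), the superharmonic function $w$ is constant up to a factor $C(K)$ on some circuit in $A(x;2\rho,4\rho)$. Testing the equation for $w$ against the potential of $A(x;4\rho,8\rho)$ gives
$$\mu_\varepsilon(S)\le\operatorname{cap}_b(x,4\rho)\max_{\partial B(x,4\rho)}w.$$
By the maximum and minimum principles, $w\ge c(K)t_r$ on $B(x,2\rho)$.

The maximum of $w$ is attained on $\bar S$. For two points of $\bar S$, the proof of (3.2) works with discs of radius at most $r/2$ along a path in $A(x;\rho/2,9\rho)$. Indeed, we follow the ray for a distance $\rho/4$, and then continue at distance at least $\rho/4$ from the pole. This gives $\sup w\le C(K)U_rt_r$, where
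$$U_r=\sup_{y\in\bar S}\sum_j\hat R_j(y)\,\frac{\hat M(B(y,Cr_j)\cap S)}{\hat M(S)}.$$
The hats indicate that the fine field is used, and that only the discs just described enter $\hat R_j$.

By scaling, the proof of Lemma 3.7 and the full support of $M$, the variables $U_r$ are tight. They depend only on the noise in the region of Lemma 3.3. So we may include the condition $U_r\le K$ in the definition of a good scale.

At such a scale, Kac's moment formula bounds the second moment of the time spent in $S$ before $\tau_D$ by $8(\sup w)^2$. The Paley–Zygmund inequality then gives $P_y^\varepsilon(\tau_D\ge ct_r)\ge c$ for all $y\in B(x,2\rho)$.

With high probability, every point of $r_J\mathbb Z^2\cap B(0,R+1)$ has at least $J/4$ such scales in $[r_J,r_J^{1/2}]$. Apply the strong Markov property at every second one of them. For large $J$ we obtain
$$\sup_{|x|\le R}P_x^\varepsilon\big(\tau_{B(x,s)}<c\min t_r\big)\le(1-c)^{J/8},$$
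where the minimum is over these grid points and scales. For fixed $J$, this minimum is tight away from zero. This proves the first claim.

**Large distances.** Let $v(x)=E^\varepsilon_x\exp(-\tau_{B(0,R')})$. Testing $\mathcal L_\varepsilon v=v$ against $\chi^2v$, where $\chi$ is the potential of $A(0;2^j,2^{j+1})$, gives
$$\int_{B(0,R+2)}v^2\,d\mu_\varepsilon\le\operatorname{cap}_b(0,2^j)\qquad\text{for }R+2\le2^j\le R'/2.$$
By scaling, the right side equals $e^{-\gamma h_{1,2^j}(0)}$ times a variable with bounded moments of all orders. The sequence $h_{1,2^j}(0)$ is a centred Gaussian random walk, so its maximum up to time $J$ exceeds $J^{1/3}$ with probability tending to one. Hence the minimum over $j$ of the right side tends to $0$ in probability.

By Lemma 3.7(2), $v$ is equicontinuous on $B(0,R+1)$, uniformly in $R'$. The $\mu_\varepsilon$-mass of each disc is tight away from zero. So $\sup_{|x|\le R}v(x)\to0$. ∎

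### 3.4 Convergence of the processes

*Proof of Theorem 2.2.* Let $\varepsilon_n\to0$. By Lemma 3.1, Proposition 3.6 and Skorokhod's representation theorem, we may pass to a subsequence along which, almost surely:

- $\mu_n\to\mu$ vaguely, and the capacities of all condensers converge;
- the constants in Lemma 3.7 are bounded for every integer $R$;
- the upper limits in $n$ of the quantities in Lemma 3.8 tend to $0$ as $t\to0$ and $R'\to\infty$.

We now argue for a fixed realization. Write $\mathcal E_n$ for the energy in the medium $e^{\gamma V_{\varepsilon_n}}$.

**Resolvents.** Fix a disc $D$, a number $\lambda>0$ and $\varphi\in C(\bar D)$. The $\lambda$-resolvent $w_n$ of $\varphi$, for the process killed outside $D$, minimizes
$$I_n(w)=\tfrac12\mathcal E_n(w)+\int(\lambda w^2-2\varphi w)\,d\mu_n$$
over functions vanishing outside $D$. The $w_n$ are bounded, have bounded energy, and are equicontinuous by Lemma 3.7.

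Suppose that $w_n\to w$ and $w_{n'}\to w'$ uniformly along two subsequences, which we pair term by term. The ratios of corresponding capacities tend to $1$. So Lemma A.4 gives functions $\tilde w_{n'}\to w$, vanishing outside $D$, with $I_{n'}(\tilde w_{n'})\le I_n(w_n)+o(1)$. By symmetry, the two minima differ by $o(1)$. Therefore
$$\lambda\int(\tilde w_{n'}-w_{n'})^2d\mu_{n'}\le I_{n'}(\tilde w_{n'})-I_{n'}(w_{n'})\to0.$$
Since $\mu$ has full support, $w=w'$. Thus $w_n$ converges uniformly.

**Heat kernels.** By Lemma 3.7(1) and Young's inequality, a fixed power of the Green operator maps $L^2(\mu_n)$ to $L^\infty$, with bounded norm. By duality and the spectral theorem, the killed heat kernel $p^{n,D}_t(x,y)$ with respect to $\mu_n$, and its time derivative, are bounded uniformly in $n$ for $t\ge t_0>0$. By Lemma 3.7(2), the kernels are equicontinuous.

The resolvents identify the Laplace transform of every limit point. Hence
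$$p^{n,D}_t\longrightarrow p^D_t\quad\text{uniformly on }\bar D\times\bar D,\ \text{for each }t>0.\tag{3.4}$$

**Paths.** The measures $P^{\varepsilon_n}_x(Z^{\varepsilon_n}_t\in\cdot)$ and $p^{n,D}_t(x,\cdot)\mu_n$ differ by a positive measure of mass $P_x^{\varepsilon_n}(\tau_D\le t)$. By Lemma 3.8 and (3.4), the transition functions converge weakly, locally uniformly in $x$. The limit is $p_t(x,\cdot)\mu$, where $p_t$ is the increasing limit of $p^D_t$ as $D\uparrow\mathbb R^2$.

The Markov property now gives convergence of finite-dimensional distributions whenever $x_n\to x$. Lemma 3.8, applied at successive exit times from small discs, gives tightness in $C([0,\infty);\mathbb R^2)$.

The limit $P_x$ is Markov and depends continuously on $x$, so it is strong Markov. It is $\mu$-symmetric because $p_t$ is symmetric. Its expected exit times from discs are finite by Lemma 3.7(1).

Finally, the pathwise argument applies equally to two interleaved sequences that have the same limiting capacities and the same $\mu$. So $(P_x)_x$ is a function of $(W,\mu)$ that does not depend on the subsequence. This proves convergence in law. For $\beta\le2$ the limit is a function of $W$ alone, and joint convergence with $W$ implies convergence in probability. ∎

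### 3.5 Localization and aging

*Proof of Theorem 2.3.* We work in the representation above. If $\beta\le2$, the limiting transition probabilities have no atoms. Then (3) follows from weak convergence.

Let $\beta>2$. The law of $Z_t$ is absolutely continuous with respect to the atomic measure $\mu$, so $Z_t$ is an atom. For any Borel set $U$,
$$P_x^\varepsilon(Z^\varepsilon_t\notin U)\le P^\varepsilon_x(\tau_D\le t)+\|p_t^{\varepsilon,D}\|_\infty\,\mu_\varepsilon(D\setminus U).$$
So (1) follows from Lemma 3.2(1), Lemma 3.8 and the tightness of $\|p_t^{\varepsilon,D}\|_\infty$.

Up to an error of at most $P^\varepsilon_x(\tau_D\le t+s)$, the first quenched probability in (2) equals
$$\iint_{|y-y'|\le R\varepsilon}p_t^{\varepsilon,D}(x,y)\,p_s^{\varepsilon,D}(y,y')\,\mu_\varepsilon(dy)\,\mu_\varepsilon(dy').$$
By Lemma 3.2(2), we may replace $R\varepsilon$ by $1/R$, with an error that vanishes in probability in the iterated limit. By (3.4), the integral then converges to
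$$\sum_yp^D_t(x,y)\,p^D_s(y,y)\,\mu(\{y\})^2.$$
Letting $D\uparrow\mathbb R^2$ gives $P_x(Z_{t+s}=Z_t)$. The second limit is obtained in the same way, and it is positive because the law of $Z_t$ is atomic.

For an atom $y$, apply the spectral theorem to $\mathbf 1_{\{y\}}\in L^2(\mu)$. This gives
$$P_y(Z_s=y)=\int_{[0,\infty)}e^{-us}\,\nu_y(du)\tag{3.5}$$
for a probability measure $\nu_y$. We have $\nu_y\ne\delta_0$, since otherwise the continuous path would stay at $y$ forever. So (3.5) lies in $(0,1)$. ∎

## 4 Proof of the convergence of capacities

In this section we prove Proposition 3.6. Fix sequences $\varepsilon_n,\varepsilon_n'\to0$, and write $a=a_{\varepsilon_n}$ and $a'=a_{\varepsilon_n'}$. For a condenser, let $X,X'$ be its capacities in these media, $u,u'$ its potentials, and $\Gamma,\Gamma'$ their energy measures. For the media $ae^f$ and $a'e^f$ we write $X(f)$, $u_f$, $\Gamma_f$ and their primed versions.

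The abbreviation w.h.p. means "with probability tending to one as $n\to\infty$". A pair $(x,r)$ is now called good if it is good for both media. Define
$$C_*=\inf\{C:\ \text{for every condenser, }X'\le CX\text{ w.h.p.}\}.$$
We will show that $C_*\le1$.

Let $\mathcal M$ be the linear span of the convolutions of bounded, compactly supported functions with the normalized mollifiers $\int_t^{2t}k(\cdot/u)u^{-3}du$, for $t\le1/4$. Each $f\in\mathcal M$ corresponds to a Cameron–Martin shift $W\mapsto W+\xi_f$ that multiplies $a_\varepsilon$ by exactly $e^f$, for all small $\varepsilon$. The class $\mathcal M$ is uniformly dense in $C_c(\mathbb R^2)$ and contains the plateau functions used below. Translating $f$, or shrinking it in space, does not change $\|\xi_f\|$. By absolute continuity, for each $f\in\mathcal M$ and $\delta>0$,
$$X'(f)\le(C_*+\delta)X(f)\quad\text{w.h.p.}\tag{4.1}$$

### 4.1 Comparison up to a constant

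**Lemma 4.1.** $C_*<\infty$.

*Proof.* Let $\nu$ be the sum of $\Gamma/X$ and normalized Lebesgue measure on a large square $Q$ containing the support of $u$. Fix a large $J$. For $x\in Q\cap r_J\mathbb Z^2$ we have $\nu(B(x,r_J))\ge cr_J^2$. By telescoping, the inequality
$$\nu(B(x,32r_j))\le e^{100}\nu(B(x,r_j))$$
fails for at most $J/8$ indices $j\le J$.

By Lemma 3.3 there is $K$, independent of the condenser, such that the following holds outside an event whose probability tends to $0$ as $J\to\infty$. Every such $x$ has a $K$-good scale in $[r_J,r_J^{1/2}]$ that satisfies this inequality. Vitali's lemma selects disjoint discs $B(x_i,s_i)$, at these scales, whose triples cover $Q$.

Let $o_i=\operatorname{osc}_{B(x_i,16s_i)}u$. By Corollary 3.5 we may assume that $o_i\le1/2$. Let $\chi_i$ be the $a'$-potential of $A(x_i;8s_i,16s_i)$, and put $\rho=\max_io_i|\nabla\chi_i|$.

Follow a curve from one plate to the other. At each stage it lies in some $B(x_i,3s_i)$, and we run it until it leaves $B(x_i,16s_i)$. This piece has $\rho$-length at least $o_i$, while $u$ changes along it by at most $o_i$. Only the last piece may be incomplete, so the curve has $\rho$-length at least $1/2$. Using Lemma A.1 to bound $o_i$, we get
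$$X'\le4\sum_io_i^2\operatorname{cap}_{a'}(x_i,8s_i)\le4K^2\sum_i\Gamma(B(x_i,32s_i))\le8e^{100}K^2X.\qquad∎$$

### 4.2 Local discrepancies

Assume from now on that $C_*>1$, and put $N_\delta=\{X'\ge(C_*-\delta)X\}$. Let $P$ be a dyadic square with side $r$ and centre $x_P$. Put
$$B_P=B(x_P,8r),\qquad\lambda_P=e^{\gamma h_r(x_P)},\qquad f_P=f((\cdot-x_P)/r).$$
Let $\Phi\subset\mathcal M$ be a finite set of $[0,1]$-valued functions supported in $B(0,6)$. Define the *discrepancy*
$$d_P=\max_{\varphi\in\Phi}\Big|\int\varphi_P\,d(C_*\Gamma-\Gamma')\Big|+\inf_w\Big\{\mathcal E_{a'}(w;B_P)+\lambda_P\sup_{B_P}|w-(u-u')|^2\Big\}.$$
Sums over $P$ run over the squares of side $r$ that meet a large fixed square.

**Lemma 4.2.** *Fix $r$ and $\delta\in(0,1)$. Then w.h.p., on $N_\delta$, we have $\sum_Pd_P\le C\sqrt\delta\,X$. The constant $C$ depends only on $C_*$.*

*Proof.* Split the squares into boundedly many classes, within each of which the discs $B_P$ are disjoint. For one class let $f=\sqrt\delta\sum_P\pm\varphi_P$, where the sign and $\varphi\in\Phi$ are chosen freely for each $P$. There are finitely many such $f$, so (4.1) holds for all of them w.h.p.

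Using $u$ as a test function gives $X(f)\le X+\int f\,d\Gamma+\delta X$. The identity $X'=\int a'\nabla u'\cdot\nabla u'_f$ and the Cauchy–Schwarz inequality give
$$X'(f)\ge\frac{X'^2}{\int e^{-f}d\Gamma'}\ge X'+\int f\,d\Gamma'-\delta X'.$$
On $N_\delta$ it follows that $\int f\,d(\Gamma'-C_*\Gamma)\le C\delta X$. Optimizing the choices bounds the sum of the first terms.

Next let $\eta>0$. By Corollary 3.5 and Lemma A.4, w.h.p. there is an admissible $\tilde u$ with $\|\tilde u-u\|_\infty\le\eta$ and $\mathcal E_{a'}(\tilde u)\le(C_*+\delta)X$. On $N_\delta$,
$$\mathcal E_{a'}(\tilde u-u')=\mathcal E_{a'}(\tilde u)-X'\le2\delta X.$$
Take $w=\tilde u-u'$ in every square. Since $\eta$ is arbitrary and $\sum_P\lambda_P/X$ is tight, this bounds the sum of the second terms. ∎

The next lemma shows that a local shift forces a definite discrepancy.

**Lemma 4.3.** *Given $K,D\ge1$ and $p>0$, there are $\varsigma>0$ and finite sets $\Phi,\mathcal F\subset\mathcal M$ of functions supported in $B(0,6)$ with the following property. For each $r$ and all large $n$ there are events $\Omega_P$, of probability at least $1-p$, determined by the noise in $B(x_P,7r)\times(0,r]$. Suppose that $\Omega_P$ holds, that $(x_P,r)$ is $K$-good, that $B(x_P,64r)$ misses the plates, and that*
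$$(\Gamma+\Gamma')(B(x_P,64r))\le D\,\Gamma(P).\tag{4.2}$$
*Then, for some $f\in\mathcal F$, the discrepancy of $P$ in the media $ae^{f_P},a'e^{f_P}$ is at least $\varsigma\,\Gamma(P)$.*

*Proof.* Rescale space, the media and the potentials so that $P=[-\frac12,\frac12]^2$, $\lambda_P=1$ and $\Gamma(P)=1$. Let $\hat h,\hat h'$ be the rescaled fine fields. The remaining coarse field is common to both media, and it and its gradient are bounded by $CK$ on $B(0,64)$.

By Lemmas A.3 and A.1, there is $C=C(K,D)$ such that, for all $f$ supported in $B(0,6)$,
$$(\Gamma_f+\Gamma_f')(B(0,32))+\operatorname*{osc}_{B(0,16)}u_f+\operatorname*{osc}_{B(0,16)}u'_f+|X'(f)-X'|\le C.\tag{4.3}$$
We choose parameters in the order $N,\Theta,\tau_1,L,I,(\varrho_l),\varsigma$. Each may depend on the preceding ones.

**Step 1. Test rectangles.** Let $\sigma=1/N$ and $m=\lceil\log N\rceil$. For $|t|\le1/10$ let
$$Q(t)=[-\sigma e^{-t},\sigma e^{-t}]\times[-\sigma e^t,\sigma e^t].$$
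Let $c(t),c'(t)$ be its left–right conductances for the parts of $\hat h,\hat h'$ at scales below $m\sigma$.

The scales between $\sigma$ and $m\sigma$ contribute a common random constant, plus a term whose supremum on the rectangles has uniform Gaussian tails. So, by Proposition 3.4, Lemma A.1 and duality, the differences between any two of the logarithms of these conductances have bounded second moments.

The function $H(t)=\mathbb E\log c(t)+\mathbb E\log c'(t)$ is increasing. By duality, each of its two terms is odd. Hence $H$ is bounded, and
$$\mathbb E\log\frac{c'(t+\theta)}{c(t)}+\mathbb E\log\frac{c'(-t)}{c(-t-\theta)}=H(t+\theta)-H(t).$$
Fix a small $\theta=\theta(C_*)$. By pigeonholing there is $t_0\in\theta\mathbb Z$ with $\mathbb E\log(c'(t_0+\theta)/c(t_0))\le\frac14\log C_*$. The second moment bound then gives
$$\mathbb P\big(c'(t_0+\theta)\le C_*^{1/2}c(t_0)\big)\ge p_0,\tag{4.4}$$
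with $p_0>0$ independent of $N$ and $n$.

Put $Q_-=Q(t_0)$ and $Q_+=Q(t_0+\theta)$. Thus $Q_+$ is shorter and taller than $Q_-$. Write $l_+$ and $b_+$ for its half-length and half-height.

**Step 2. The event $\Omega_P$.** Consider the loops $\partial[-s,s]^2$ with $s\in[2,3]\cap4m^4\sigma\mathbb Z$. On each side of each loop mark *sites* with spacing $4m\sigma$, stopping at a distance between $4m\sigma$ and $8m\sigma$ from the corners. At each site place copies of $Q_\pm$, with their left–right direction along the side. A site *passes* if the event in (4.4) occurs there. On a given loop these events are independent.

Let $\hat h_s$ be the part of $\hat h$ at scales above $s$. The event $\Omega_P$ requires the following.

(a) Among any $m^2$ consecutive sites on a side, at least one passes. Moreover, $|\nabla\hat h_{m\sigma}|\le C\sqrt m/(m\sigma)$ on $B(0,6)$.

(b) With $s_0=\sigma/100$, we have $\operatorname{cap}_{\exp(\pm\gamma\hat h)}(x,s_0)\le N^{1/50}e^{\pm\gamma\hat h_\sigma(y)}$ whenever $x\in s_0\mathbb Z^2\cap B(0,5)$ and $|x-y|\le m^4\sigma$.

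(c) For all dyadic $s\le1/8$ and $x\in s\mathbb Z^2\cap B(0,6)$, the capacities $\operatorname{cap}(x,s)$ for $e^{\pm\gamma\hat h}$ and $e^{\pm\gamma\hat h'}$ are at most $\Theta s^{-C}$.

The probabilities of (a) and (b) tend to $1$ as $N\to\infty$, uniformly in large $n$. This follows from (4.4), Proposition 3.4 and Gaussian union bounds. For (b), note that $\operatorname{Var}(\hat h_\sigma(x)-\hat h_\sigma(y))\le C\log m$. The probability of (c) tends to $1$ as $\Theta\to\infty$, by Markov's inequality.

By (a), the scales above $m\sigma$ vary by $o(1)$ on each rectangle as $N\to\infty$. So at a passing site, the $a'$-conductance $c_i'$ of $Q_+$ and the $a$-conductance $c_i$ of $Q_-$ satisfy
$$c_i'\le\kappa_0c_i,\qquad\kappa_0:=C_*^{3/4}<C_*.\tag{4.5}$$

**Step 3. A ring of resistors.** By (4.2), one of the loops has an $m^4\sigma$-neighbourhood of $\Gamma$-mass at most $Cm^4\sigma$. Let $x_i$ be its passing sites, in cyclic order. The arc from $x_i$ to $x_{i+1}$ has length at most $Cm^3\sigma$. Let $y_i$ be its midpoint. Near $x_i$ use coordinates $(\mathsf x,\mathsf y)$ along and across the loop. Choose $\psi,\varphi,\omega\in\mathcal M$ as follows.

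- *Leads.* We have $\psi\ge0$, and $\{\psi>0\}$ has one component $S_i$ for each arc. The set $S_i$ lies within $2\sigma$ of the arc. It contains the two facing sides of the rectangles $Q_-$ at $x_i$ and $x_{i+1}$, and the part of the arc between them. Near each site it avoids $\{|\mathsf x|\le l_+\}$.
- *Resistors.* We have $0\le\varphi\le1$ and $\varphi=1$ on each $Q_-$. The support of $\varphi$ lies in the sets $\{|\mathsf x|<2\sigma,\ |\mathsf y|<b_+\}$.
- *Insulation.* We have $0\le\omega\le1$ and $\omega=1$ on each $B(x_i,4\sigma)$. The support of $\omega$ lies in $U=\bigcup_iB(x_i,5\sigma)$.

For fixed $N$ there are finitely many configurations, and we fix one choice of these functions for each. For $\varrho>0$ and $\tau\in\{0,\dots,\tau_1\}$ put
$$f=f_{\varrho,\tau}=\varrho\psi-L\omega+(L+\tau)\varphi,\qquad Y(\varrho,\tau)=\int\varphi\,d\Gamma_f,\qquad Y'(\varrho,\tau)=\int\varphi\,d\Gamma'_f.$$
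Then $f\ge0$ off $U$, $f\ge\tau$ on each $Q_-$, and $f\le\tau\varphi$ off the leads.

Let $o_\varrho(1)$ denote a deterministic error that tends to $0$ as $\varrho\to\infty$, with the earlier parameters fixed. By (c), (4.3) and Lemma A.1,
$$\operatorname*{osc}_{\mathcal K}u_f+\operatorname*{osc}_{\mathcal K}u_f'=o_\varrho(1)\qquad\text{for each compact }\mathcal K\subset S_i.\tag{4.6}$$

**Step 4. The resistors carry energy.** Using discs of radius $s_0$, build cutoffs $\chi_i$ that equal $1$ on $S_i$ and have disjoint supports. Put $w=\sum_i\chi_i(u-u(y_i))$. Each lead is covered by $O(m^3)$ such discs. By (b) and Lemma A.1, which bounds both the energy of $\chi_i$ and the oscillation of $u$ on its support,
$$\mathcal E_a(w)\le Cm^6N^{2/50}\cdot m^4\sigma\le1/10$$
for large $N$. The function $u-w$ is constant on each lead, and $f_{\varrho,0}\le0$ elsewhere. So $X(f_{\varrho,0})\le X+1/10$.

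Apply the same construction to the conjugate $v$ of $u$, the medium $1/a$ and the discs of $U$. It gives a function $w^*$, supported near the loop, with $\nabla w^*=\nabla v$ on $U$ and $\mathcal E_{1/a}(w^*)\le1/10$. By (A.1), for every $f=f_{\varrho,\tau}$,
$$X(f)\ge\mathcal E_a(u_f;U^c)\ge X-\tfrac1{10}+\mathcal E_a(u_f-u;P).$$

For large $\varrho$, we have $f_{\varrho,\tau_1}\ge\tau_1$ on a fixed neighbourhood of the loop. By (c), (4.3) and Lemma A.1, the corresponding potential oscillates by at most $Ce^{-\tau_1/2}$ on the loop, and hence inside it. Choose $\tau_1$ so large that, by Caccioppoli's inequality, its energy in $P$ is at most $1/100$. Since $\Gamma(P)=1$, we get $X(f_{\varrho,\tau_1})\ge X+7/10$.

Using $u_{f_{\varrho,\tau}}$ as a test function gives $X(f_{\varrho,\tau+1})-X(f_{\varrho,\tau})\le(e-1)Y(\varrho,\tau)$. Therefore, for all large $\varrho$,
$$\sum_{\tau<\tau_1}Y(\varrho,\tau)\ge1/3.\tag{4.7}$$

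**Step 5. Energy in terms of voltages.** Let $\Delta_i=u_f(y_i)-u_f(y_{i-1})$, and define $\Delta_i'$ likewise. By (4.6), $u_f$ is almost constant on the left and right sides of each $Q_-$. So
$$Y(\varrho,\tau)\ge e^\tau\sum_ic_i\Delta_i^2-o_\varrho(1).\tag{4.8}$$

We claim that if $\varrho'$ is large enough in terms of $\varrho$, then
$$Y'(\varrho',\tau)\le e^\tau\sum_ic_i'\Delta_i'^2+X'(f_{\varrho',\tau})-X'(f_{\varrho,\tau})+Ce^{-L/2}.\tag{4.9}$$
Here the $\Delta_i'$ belong to $w=u'_{f_{\varrho',\tau}}$, and $C$ does not depend on $L,\varrho,\varrho'$.

On the strip $\{|\mathsf x|<3\sigma,\ |\mathsf y|<b_+\}$ at $x_i$, define a function $\pi$ as follows. It equals $w(y_{i-1})$ to the left of $Q_+$ and $w(y_i)$ to the right of $Q_+$. In $Q_+$ it minimizes the $a'$-energy. By (c), there is a cutoff $\chi$ of bounded $a'$-energy that is supported in these strips and equals $1$ on $\operatorname{supp}\varphi$. We use $\chi\pi+(1-\chi)w$ as a test function in the medium $a'\exp(f_{\varrho,\tau})$.

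On $\{\chi=1\}$ its energy is at most $e^\tau\sum_ic_i'\Delta_i'^2$. Since $f_{\varrho,\tau}\le f_{\varrho',\tau}$, the energy of $w$ on $\{\chi<1\}$ is at most $X'(f_{\varrho',\tau})-Y'(\varrho',\tau)$. On $\{0<\chi<1\}$ we have $f_{\varrho,\tau}=\varrho\psi-L$. By Young's inequality and (4.3), the additional cost there is at most
$$Ce^{-L/2}+Ce^{L/2}\int_{0<\chi<1}e^{\varrho\psi-L}a'\big(|\nabla\pi|^2+|\nabla\chi|^2(w-\pi)^2\big).$$
We have $\nabla\pi=0$ on the leads. So the part of the integral over $\{\varrho\psi<1\}$ is at most $Ce^{-L}$, by (4.3) and (c). The set $\{\varrho\psi\ge1\}$ is a compact subset of the leads, and there $w-\pi=o_{\varrho'}(1)$ by (4.6). This proves (4.9).

**Step 6. Conclusion.** Put $\eta=(C_*-\kappa_0)/30$, and choose $L$ with $C\tau_1e^{-L/2}\le\eta$. Take a large $I$, and then $\varrho_0<\dots<\varrho_I$, with $\varrho_0$ large and (4.9) valid for consecutive terms. Let $\mathcal F$ consist of all the $f_{\varrho_l,\tau}$, and $\Phi$ of all the $\varphi$, over all configurations.

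The increments in (4.9) telescope in $l$. By (4.3), for some $l$ their sum over $\tau<\tau_1$ is at most $C\tau_1/I\le\eta$.

Suppose that the discrepancy is less than $\varsigma$ for all the functions $f_{\varrho_{l+1},\tau}$. Then $C_*Y\le Y'+\varsigma$. Also, $u_f-u_f'$ is uniformly within $\sqrt\varsigma$ of a function whose energy in $B(0,8)$ is at most $\varsigma$. Apply Lemma A.1 to that function, with small discs covering the loop. This gives a connected set that passes close to every $y_i$, on which the function oscillates by at most $C\sqrt\varsigma$. With (4.6) we obtain
$$|\Delta_i-\Delta_i'|\le C\sqrt\varsigma+o_\varrho(1).$$

Now combine (4.5), (4.8) and (4.9), and sum over $\tau$. If $\varrho_0$ is large and $\varsigma$ is small, we obtain
$$(C_*-\kappa_0)\sum_{\tau<\tau_1}Y(\varrho_{l+1},\tau)\le4\eta.$$
This contradicts (4.7). ∎

### 4.3 Improving the optimal constant

*Proof of Proposition 3.6.* Suppose that $C_*>1$. Fix a condenser, and pass to a subsequence along which $X'/X$ converges in law. Let $\delta<\delta'<1$ be such that $C_*-\delta$ and $C_*-\delta'$ are not atoms of the limit law. Write $\pi(\delta)=\lim_n\mathbb P(N_\delta)$.

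Choose $K$ by Lemma 3.3, so that all but a fraction $1/10$ of the scales are good for both media. Choose $D=CC_*$ so that, when $X'\le2C_*X$, the squares violating (4.2) have total $\Gamma$-mass at most $X/10$. This is possible because the discs in (4.2) have bounded overlap.

For a square $P$, let $X^{\rm w},X^{\rm f}$ and $\Lambda=X^{\rm w}-X^{\rm f}$ be the quantities of Lemma A.3 for the disc $B_P$, and similarly with primes. For small $\theta>0$, let $H_P$ be the event that $(x_P,r)$ is $K$-good, that $B(x_P,64r)$ misses the plates, and that
$$\Lambda\le\theta X^{\rm f},\qquad\Lambda'\le\theta X'^{\rm f},\qquad X'^{\rm w}\ge(C_*-\delta)X^{\rm f}.$$
Neither $H_P$ nor these quantities depend on the noise in $B(x_P,7r)\times(0,r]$. We take $\theta$ so small that $H_P\subset N_{\delta'}$. Define
$$S_r=\sum_P\mathbf 1_{H_P}\mathbf 1_{\{(4.2)\}}\,\Gamma(P)/X^{\rm f}.$$

**Upper bound.** By Lemma A.3, $\Gamma(P)\le\Lambda$ and $\sum_P\mathbf 1_{H_P}\Lambda/X^{\rm f}\le C_0K^2\mathbf 1_{N_{\delta'}}$. Apply Lemma 4.3 with $p=1/(20C_0K^2)$. Add to $\Omega_P$ the condition that $|\langle W,\xi_{f_P}\rangle|\le A$ for all $f\in\mathcal F$. For large $A$, it then fails with probability at most $2p$.

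By independence, the squares on which $\Omega_P$ fails contribute at most $\frac1{10}\mathbb P(N_{\delta'})$ to $\mathbb ES_r$. For the other squares we use Lemma 4.3 and then the Cameron–Martin formula. On $\Omega_P$ the Cameron–Martin densities are bounded below, and the shifts preserve $H_P$ and $X^{\rm f}$. So these squares contribute at most
$$C\sum_P\mathbb E\big[\mathbf 1_{H_P}\min(d_P/X^{\rm f},1)\big].$$
By Lemma 4.2, for each fixed $r$,
$$\limsup_n\mathbb ES_r\le\big(\tfrac1{10}+C_1\sqrt{\delta'}\big)\pi(\delta').\tag{4.10}$$
The constant $C_1$ does not depend on the condenser, on $r$, or on $\delta,\delta'$.

**Lower bound.** Consider the scales $r_j$ with $J<j\le2J$. Outside an event whose probability tends to $0$ as $J\to\infty$, uniformly in large $n$, the following hold.

- For each dyadic square of side $r_{2J}$, at most $J/5$ of the squares containing it at these scales fail to be good. This is Lemma 3.3.
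- Every good square away from the plates satisfies $\Lambda\le\theta X^{\rm f}$ and $\Lambda'\le\theta X'^{\rm f}$. This follows from Lemma A.3 and Corollary 3.5.
- The squares near the plates have $\Gamma$-mass at most $X/10$. This follows from Corollary 3.5 and the identity $\Gamma(\{s<u<t\})=(t-s)X$.

On $N_\delta$ we have $X'^{\rm w}\ge X'\ge(C_*-\delta)X^{\rm f}$. So on $N_\delta\cap\{X'\le2C_*X\}$, outside the exceptional event, the average of $S_{r_j}$ over these $j$ is at least $1/2$.

Let $n\to\infty$, then $J\to\infty$, then $\delta'\downarrow\delta$. With (4.10) this gives
$$\tfrac12\pi(\delta)\le\big(\tfrac1{10}+C_1\sqrt\delta\big)\pi(\delta).$$
So $\pi(\delta)=0$ for $\delta<\delta_0$, where $\delta_0>0$ depends neither on the condenser nor on the subsequence. Hence $X'\le(C_*-\delta_0/2)X$ w.h.p. for every condenser. This contradicts the definition of $C_*$.

Thus $C_*\le1$. Exchanging the two sequences gives $X'/X\to1$ in probability. The sequences were arbitrary and the capacities are tight in $(0,\infty)$, so they converge in probability to a limit in $(0,\infty)$.

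By absolute continuity, the same holds for the media $a_\varepsilon e^f$ with $f\in\mathcal M$. The logarithm of a capacity is $1$-Lipschitz in $f$ for the uniform norm on a bounded set. So the result extends to every continuous $f$. Finally, condition on the independent field $g$ and take $f=\gamma g$. ∎

## 5 Examples

### 5.1 A Brownian particle in a log-correlated potential

The field $g$ is a smooth potential with $\operatorname{Var}g(x)=2\log|x|+O(1)$ for large $|x|$. Let $Y$ solve
$$dY_t=\tfrac\gamma2\nabla g(Y_t)\,dt+dB_t,\qquad Y_0=0.$$
Take $\beta=\gamma$, and let $L(t)$ be the inverse of the eventually increasing function $T(L)=L^2/c_{1/L}$. Up to constant factors, $L(t)$ is asymptotic to
$$t^{1/(2+\gamma^2/2)}\quad(\gamma<2),\qquad t^{1/4}(\log t)^{1/8}\quad(\gamma=2),\qquad t^{1/(2\gamma)}(\log t)^{3/8}\quad(\gamma>2).$$

**Theorem 5.1.** *Let $\gamma>0$.*

*(1) As $t\to\infty$, the quenched law of $(Y_{ts}/L(t))_{s\ge0}$ converges in distribution to $P_0$. Under the annealed law, $Z$ is self-similar with index $1/z$.*

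*(2) Let $\gamma>2$ and $\eta>0$. There is $N$ such that, for all large $t$, with probability at least $1-\eta$ some $N$ unit squares carry mass at least $1-\eta$ of the quenched law of $Y_t$. If $\gamma\le2$, the largest quenched probability of a unit square tends to $0$ in probability.*

*(3) For $\theta>1$, under the annealed law $\mathbf P$,*
$$\lim_{R\to\infty}\lim_{t\to\infty}\mathbf P(|Y_{\theta t}-Y_t|\le R)=\mathcal A(\theta):=\mathbb EP_0(Z_\theta=Z_1).$$
*If $\gamma>2$, then $\mathcal A$ is continuous and strictly decreasing, with $\mathcal A(1+)=1$ and $\mathcal A(\infty)=0$. If $\gamma\le2$, then $\mathcal A=0$.*

*Proof.* The field $g(L\,\cdot)$ has the law of $V_{1/L}-V_{1/L}(0)$. When $\beta=\gamma$, additive constants do not affect the generator. So the quenched law of $(Y_{T(L)s}/L)_s$ is distributed as $P^{1/L}_0$. The limit statements now follow from Theorems 2.2 and 2.3. Self-similarity follows because $T$ is regularly varying with index $z$.

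Let $\gamma>2$. Continuity, strict monotonicity and $\mathcal A(1+)=1$ follow from (3.5). By self-similarity, $\mathcal A(\theta)=\mathbb EP_0(Z_1=Z_{1/\theta})$. By continuity of paths, its upper limit as $\theta\to\infty$ is at most $\mathbb EP_0(Z_1=0)$. This is zero, because $M$ is stationary and so has no atom at the origin. ∎

### 5.2 Bouchaud dynamics

In Bouchaud's trap model with depths $\tau_x$ and parameter $\mathsf a\in[0,1]$, the walk jumps from $x$ to a neighbour $y$ at rate $\tau_x^{\mathsf a-1}\tau_y^{\mathsf a}$. Its speed measure is $\tau$, and its conductances are $(\tau_x\tau_y)^{\mathsf a}$. For $\tau=e^{\beta V_\varepsilon}$, the continuum analogue is $Z^\varepsilon$ with $\gamma=2\mathsf a\beta$. So Theorems 2.2 and 2.3 cover every $\mathsf a\in(0,1)$ at every temperature.

The endpoint $\mathsf a=0$ is Brownian motion time-changed by GMC, and there (3.3) fails. For $\beta>2$ this exclusion is necessary, since a Brownian trace misses the atoms of an independent measure. Thus an arbitrarily weak coupling between the conductance and the field produces a localized diffusion limit.

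## Appendix A. Planar capacities

A *medium* is a smooth positive function $b$. Test functions are continuous and locally in $H^1$. Put $\Gamma_b(w)=b|\nabla w|^2dx$ and $\mathcal E_b(w;U)=\Gamma_b(w)(U)$. We omit $U$ when it is the whole plane.

A *condenser* is a pair of disjoint nonempty closed *plates*. The plate $\Pi_1$ is a finite union of dyadic squares. The plate $\Pi_0$ is such a union together with the exterior of a large square. A function is *admissible* if it equals $i$ on $\Pi_i$. The minimal energy of an admissible function is the *capacity*, and the minimizer is the *potential*. The same terms apply to annuli.

For a family $\mathcal C$ of curves, $\operatorname{Mod}_b(\mathcal C)$ is the infimum of $\int b\rho^2$ over all $\rho\ge0$ that give each curve $\rho$-length at least $1$. It is subadditive in $\mathcal C$, increasing and concave in $b$, and conformally invariant. The capacity is the modulus of the curves joining the plates.

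The *conductance* of a rectangle is the modulus of its left–right crossings. A $b$-harmonic function $u$ has a local conjugate $v$, defined by $\nabla^\perp v=b\nabla u$. It is $1/b$-harmonic and has the same energy measure. This gives *duality*: the left–right conductance for $b$ is the reciprocal of the top–bottom conductance for $1/b$.

**Lemma A.1.** *Let a connected compact set $\Sigma$ be covered by finitely many discs $B(x_i,s_i)$, each of which meets it.*

*(1) There is a cutoff that equals $1$ on $\Sigma$, vanishes outside $\bigcup_iB(x_i,2s_i)$, and has energy at most $\sum_i\operatorname{cap}_b(x_i,s_i)$.*

*(2) For every $w$, each annulus $A_i=A(x_i;s_i,2s_i)$ contains a circuit around $x_i$ on which*
$$\operatorname{osc}w\le\ell_i:=\big(\operatorname{cap}_{1/b}(x_i,s_i)\,\mathcal E_b(w;A_i)\big)^{1/2}.$$
*Some of these circuits form a connected set that encloses every point of $\Sigma$, and on it $\operatorname{osc}w\le\sum_i\ell_i$. If $w$ satisfies the maximum and minimum principles inside the circuits, then $\operatorname{osc}_\Sigma w\le\sum_i\ell_i$.*

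*Proof.* For (1), take the maximum of the potentials of the annuli. For (2), let $\chi$ be the $1/b$-potential of $A_i$. The coarea formula gives
$$\int_0^1\int_{\chi=t}|\nabla w|\,ds\,dt=\int|\nabla w||\nabla\chi|\le\ell_i,$$
so some regular level set contains the required circuit. Keep the circuits whose interiors are maximal under inclusion. These interiors cover $\Sigma$, and two of them that overlap have intersecting boundaries. ∎

We say that $u$ is *harmonic up to a plate* in a disc $B$ if it is $b$-harmonic in $B\setminus\Pi$ and constant on $\Pi$. Here $\Pi$ is a closed set, possibly empty, and every component of $\Pi$ that meets $B$ also leaves $B$. Such a function satisfies the maximum and minimum principles inside every circuit in $B$.

**Lemma A.2.** *Suppose that $\operatorname{cap}_b(x,s)\le K\lambda$ and $\operatorname{cap}_{1/b}(x,s)\le K/\lambda$ for $s=\rho,2\rho,4\rho$. Let $u$ be harmonic up to a plate $\Pi$ in $B(x,8\rho)$.*

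*(1) $\mathcal E_b(u;B(x,\rho))\le4K^2\mathcal E_b(u;A(x;2\rho,4\rho))$.*

*(2) Every positive superharmonic function $w$ in $B(x,8\rho)$ satisfies $\max w\le e^{2K}\min w$ on some circuit in $A(x;2\rho,4\rho)$. If $\Pi$ misses $B(x,8\rho)$ or meets $B(x,2\rho)$, then*
$$\operatorname*{osc}_{B(x,2\rho)}u\le(1-e^{-2K})\operatorname*{osc}_{B(x,8\rho)}u.$$

*Proof.* Let $m$ be a value of $u$ in $B(x,2\rho)$, chosen on $\Pi$ if possible. Let $\chi$ be the potential of $A(x;\rho,2\rho)$. Testing against $\chi^2(u-m)$ gives Caccioppoli's inequality
$$\int b\chi^2|\nabla u|^2\le4\int b(u-m)^2|\nabla\chi|^2.$$
Bounding $|u-m|$ by Lemma A.1 proves (1).

For (2), test against $\chi^2/w$, where $\chi$ is now the potential of $A(x;4\rho,8\rho)$. This gives $\mathcal E_b(\log w;B(x,4\rho))\le4K\lambda$, and Lemma A.1 provides the circuit.

If $\Pi$ misses $B(x,8\rho)$, apply this to $u-\inf u$. If $\Pi$ meets $B(x,2\rho)$, it meets the circuit. In that case apply it to the two functions $\sup(u-m)_\pm-(u-m)_\pm$. In each case add a small positive constant, and then let it tend to zero. ∎

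Let $u$ be the potential of a condenser, with capacity $X$. Let $w$ and $w^*$ be compactly supported in a disc that misses the plates, and let $v$ be the conjugate of $u$ in that disc. Then $\mathcal E_b(u-w)=X+\mathcal E_b(w)$.

The flow $J=b\nabla u-\nabla^\perp w^*$ satisfies $\int J\cdot\nabla\tilde u=X$ for every admissible $\tilde u$, and $\int|J|^2/b=X+\mathcal E_{1/b}(w^*)$. If $\nabla w^*=\nabla v$ on a set $U$, then $J=0$ there. Expanding the square gives
$$\mathcal E_b(\tilde u;U^c)=X-\mathcal E_{1/b}(w^*)+\int_{U^c}b\,|\nabla\tilde u-J/b|^2.\tag{A.1}$$

**Lemma A.3.** *Assume the capacity bounds of Lemma A.2, and suppose that $B(x,8\rho)$ misses the plates. Put $B=B(x,\rho)$. Let $X^{\rm w}$ be the minimal energy of admissible functions that are constant on $B$. Let $X^{\rm f}$ be the minimal energy outside $B$ of admissible functions. Then*
$$\Lambda:=X^{\rm w}-X^{\rm f}\le CK^2\mathcal E_b(u;B(x,4\rho)).$$
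*If a medium $\tilde b$ equals $b$ outside $B$, then its capacity lies in $[X^{\rm f},X^{\rm w}]$, and its potential $\tilde u$ satisfies*
$$\mathcal E_{\tilde b}(\tilde u;B)\le\Lambda,\qquad\mathcal E_b(\tilde u-u;B^c)\le4\Lambda.$$

*Proof.* Take $w=\chi(u-u(x))$ and $w^*=\chi^*(v-v(x))$, where $\chi,\chi^*$ are the potentials of $A(x;\rho,2\rho)$ for $b$ and $1/b$. By Lemma A.1, both have energy at most $CK^2\mathcal E_b(u;B(x,4\rho))$ in their respective media. The first bounds $X^{\rm w}-X$. The second bounds $X-X^{\rm f}$, by (A.1).

If $u^{\rm f}$ attains $X^{\rm f}$, then every admissible $\tilde u$ satisfies
$$\mathcal E_b(\tilde u;B^c)=X^{\rm f}+\mathcal E_b(\tilde u-u^{\rm f};B^c).$$
Since the capacity for $\tilde b$ is at most $X^{\rm w}$, the remaining claims follow. ∎

**Lemma A.4.** *Fix $R$, $\eta>0$ and a modulus of continuity. There is a finite family of condensers with the following property. Suppose that their capacities for $b'$ are at most $\kappa$ times their capacities for $b$. Let $w$ be supported in $B(0,R)$, have the given modulus of continuity, and satisfy $|w|\le1$. Then there is $\tilde w$, equal to $w$ on $\{w=0\}\cup\{w=1\}$, such that*
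$$\|\tilde w-w\|_\infty\le\eta,\qquad\mathcal E_{b'}(\tilde w)\le\kappa(1+\eta)\,\mathcal E_b(w).$$

*Proof.* By treating positive and negative parts separately, we may assume $w\ge0$. Take $N\ge1/\eta$ and a small $\theta>0$. For $0\le j<N$, enlarge the sets $\{w\le j/N\}$ and $\{w\ge(j+1)/N\}$ to unions of dyadic squares. Choose the mesh so that $w$ oscillates by at most $\theta/N$ on each square. Only finitely many condensers can arise in this way.

A truncation of $w$ shows that the $j$-th condenser has $b$-capacity at most
$$N^2(1-2\theta)^{-2}\,\mathcal E_b\big(w;\{j/N<w<(j+1)/N\}\big).$$
Let $\chi_j$ be its $b'$-potential, with $\chi_j=0$ if the upper plate is empty. The gradients of the $\chi_j$ live on disjoint sets. So $\tilde w=N^{-1}\sum_j\chi_j$ has the required properties when $\theta$ is small. ∎
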